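\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptions}{The Assumptions}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ccx}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Nb}{\mathcal{N}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title{Carpet Julia sets that attain their conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
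Sierpi\'nski carpets arise on both sides of Sullivan's dictionary, and a basic problem in their quasisymmetric geometry is whether they carry a metric of least dimension. We give an explicit sequence of hyperbolic postcritically-finite rational maps whose Julia sets are Sierpi\'nski carpets quasisymmetric to Ahlfors regular Loewner spaces. In particular, these Julia sets attain their conformal dimension, in contrast with the standard Sierpi\'nski carpet. The optimal metric is built from a single nonlinear harmonic function, which we show to oscillate by a definite amount on every continuum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A branched self-covering of the $2$-sphere of degree at least two with finite critical orbits is called a Thurston map. When such a map expands an invariant set, it gives that set a geometry which is well defined up to quasisymmetry \cite{BM}. Under Sullivan's dictionary this corresponds to the visual geometry on the boundary of a Gromov hyperbolic group. In both settings, uniformization asks for a best metric in the quasisymmetry class.

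Dimension gives the word ``best'' a meaning. The \emph{Ahlfors regular conformal dimension} of a metric space is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to it. M.~Bonk and B.~Kleiner \cite{BK} proved that if this infimum exceeds $1$ and is attained for the boundary of a hyperbolic group, then the boundary is quasisymmetric to a \emph{Loewner space}. These are the spaces on which quasiconformal analysis works as it does in Euclidean space \cite{HK}. For maps of the sphere, attainment is very restrictive.

\begin{theorem*}[P.~Ha\"issinsky \& K.~M.~Pilgrim \cite{HP14}]
If a topologically coarse expanding conformal map of $S^2$ attains its Ahlfors regular conformal dimension, then it is topologically conjugate to a rational map or to a quotient of an affine map of a torus.
\end{theorem*}

For spheres, recent preprints prove Cannon's conjecture \cite{OAI} and the Bonk--Geyer--Pilgrim formula for the conformal dimension \cite{BS}. The next case is the Sierpi\'nski carpet. Z.~Li and X.~Shi \cite{LS} study subsystems of expanding Thurston maps as counterparts of subgroups, with invariant carpets and the Kapovich--Kleiner conjecture as motivation. They develop the ergodic theory of these systems through the tiles of an invariant Jordan curve. We start from the same tile structures and ask whether a dynamically defined carpet can have a best metric.

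The recent results on this question are negative. Kleiner \cite{Kl} conjectured that a self-similar space with the combinatorial Loewner property is quasisymmetric to a Loewner space, and M.~Bourdon and B.~Kleiner \cite{BoK} verified that property for the standard carpet and for many group boundaries. R.~Anttila and S.~Eriksson-Bique \cite{AE} disproved the conjecture. The preprint \cite{SC} shows that the standard carpet, which underlies one of the basic examples of \cite{LS}, does not attain its Ahlfors regular conformal dimension.

Loewner carpets do exist: see J.~M.~Mackay, J.~T.~Tyson, and K.~Wildrick \cite{MTW} in dimension $2$, and J.~Cheeger and S.~Eriksson-Bique \cite{CE} in smaller dimensions. Those spaces are designed together with their metrics. For Julia sets, attainment is known for circles, arcs, the sphere, and some Cantor sets of circles (see \cite{HP12} for the last case). For carpet Julia sets there are estimates and characterizations of the conformal dimension \cite{HP12,Pa,PT}. To our knowledge, no carpet Julia set was known to attain it.

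\subsection{Main results}

Let $\Ch_L$ be the Chebyshev polynomial of degree $L$, so that $\Ch_L(\cos\theta)=\cos L\theta$. Define a rational map of degree $6L$ by
\begin{equation}\label{eq:map}
f_L(z):=\frac{1-\Ch_L\bigl(1-2g(z)\bigr)}{2},\qquad\text{where}\quad g(z):=\frac{4\,(z^2-z+1)^3}{27\,z^2(z-1)^2}.
\end{equation}
It is hyperbolic and postcritically finite.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $L$, the Julia set $\J$ of $f_L$ is a Sierpi\'nski carpet, and there are a metric $d$ on $\J$ and a number $Q$ with
\begin{equation}\label{eq:Qbounds}
1+\frac{\log(3/2)}{\log(6L)}\leqslant Q\leqslant 1+\frac{\log 3}{\log(2L)}
\end{equation}
such that the following statements hold:
\begin{enumerate}
\item[(i)] $d$ is quasisymmetrically equivalent to the chordal metric on $\J$.
\item[(ii)] $(\J,d)$ is Ahlfors $Q$-regular.
\item[(iii)] $(\J,d)$ is a $Q$-Loewner space.
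\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
There are infinitely many pairwise quasisymmetrically inequivalent carpet Julia sets of hyperbolic rational maps that attain their conformal dimension and their Ahlfors regular conformal dimension.
\end{corollary}

Both results are proved in Section~\ref{sec:metric}.

\begin{rmk}
We do not compute $Q$ exactly or estimate how large $L$ must be. Our argument does not cover the barycentric subdivision map $f_1=g$, and we prove nothing here about boundaries of groups.
\end{rmk}

\subsection{Strategy and organization of the paper}

We construct a continuous function $h\colon\J\to\R$ and let $d(x,y)$ be the infimum of the oscillation of $h$ on continua containing $x$ and $y$. The function $h$ is a limit of discrete $Q$-harmonic functions $u$, and their energies converge to the Ahlfors regular measure. The idea of looking for the optimal measure among energy measures comes from N.~Kajino and M.~Murugan \cite{KM} and M.~Murugan and R.~Shimizu \cite{MS}. The difficulty is to show that $u$ does not degenerate at any place or scale. Two estimates do this.

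First, each tile of $f_L$ is a junction of three legs of length $L$. We show that the energy of $u$ in a tile is bounded in terms of its oscillation on \emph{any} path across the tile, up to an error of $e^{-cL}$ times the energy of the neighboring tiles (Proposition~\ref{prop:neck}). This is a Saint-Venant type estimate, proved by the usual hole-filling argument.

Second, the energies of neighboring tiles differ by at most a power of $L$, so the error can be absorbed. Here we use planarity. As in the rectangle tilings of \cite{BSST}, the function $u$ and its conjugate turn the Fatou components into parallel slits. We show that at most two long slits can come near a given point. This gives a quantitative unique continuation argument, similar in spirit to Tutte's proof that harmonic drawings of planar graphs do not degenerate \cite{Tu}. Each of the two estimates improves the other, and an induction from fine scales to coarse ones closes when $L$ is large.

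Sections~\ref{sec:notation}--\ref{sec:assumptions} contain notation, preliminaries, and standing assumptions. In Section~\ref{sec:critical} we bound combinatorial moduli uniformly in $L$, using the reflection method of \cite{BB,BoK}. The two estimates are proved in Sections~\ref{sec:harmonic} and~\ref{sec:nondeg}, and the metric is constructed in Section~\ref{sec:metric}.

\section{Notation}\label{sec:notation}

We write $\osc_S u:=\sup_S u-\inf_S u$, and $|U|$ for the length of an interval $U$. On $\ccx$, the symbol $|x-y|$ denotes chordal distance, and derivatives are spherical.

In Sections~\ref{sec:critical}--\ref{sec:nondeg}, the letters $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line. In particular they do not depend on $L$ or on any level of tiles. We write
\[
s\lesssim t\quad\text{if } s\leqslant Ct,\qquad\qquad s\preceq t\quad\text{if } s\leqslant L^Ct .
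\]
In Lemma~\ref{lem:geometry} and Section~\ref{sec:metric}, constants may depend on $L$. There $s\asymp t$ means $C^{-1}t\leqslant s\leqslant Ct$.

\section{Preliminaries}

\subsection{Conformal dimension and Loewner spaces}

Two metrics $d_1$, $d_2$ on a set are \emph{quasisymmetrically equivalent} if there is a homeomorphism $\eta$ of $[0,+\infty)$ with $d_2(x,y)/d_2(x,z)\leqslant\eta\bigl(d_1(x,y)/d_1(x,z)\bigr)$ whenever $x\neq z$. The \emph{conformal dimension} of a metric space is the infimum of the Hausdorff dimensions of such equivalent metrics.

A compact metric space $X$ is \emph{Ahlfors $Q$-regular} if it has a Borel measure $\mu$ with $\mu(B(x,r))$ comparable to $r^Q$ for $0<r\leqslant\diam X$. The \emph{$Q$-modulus} of a family of curves is the infimum of $\int\varrho^Q\,\mathrm{d}\mu$ over Borel functions $\varrho\geqslant0$ whose integral along each rectifiable curve of the family is at least $1$. A connected Ahlfors $Q$-regular space is \emph{$Q$-Loewner} if for each $t>0$ the modulus of the curves joining disjoint non-degenerate continua $E$, $F$ has a positive lower bound whenever $\operatorname{dist}(E,F)\leqslant t\min\{\diam E,\diam F\}$.

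\begin{theorem}[J.~T.~Tyson \cite{Ty}; see {\cite[Theorem~15.10]{He}}]\label{thm:tyson}
Let $Q>1$. If a compact Ahlfors $Q$-regular space has a family of non-constant curves of positive $Q$-modulus, then every quasisymmetrically equivalent metric has Hausdorff dimension at least $Q$.
\end{theorem}

\subsection{The tiles of $f_L$}

Fix $L\geqslant2$ and write $f:=f_L$. Let $\mathcal{C}:=\R\cup\{\infty\}$ and $P:=\{0,1,\infty\}$. Let $W$ be the closed upper half-plane, regarded as a triangle with vertex set $P$.

The map $g$ is invariant under the six M\"obius maps permuting $P$, and its critical values form the set $P$. The set $g^{-1}(\mathcal{C})$ cuts $W$ into the six \emph{chambers} of its barycentric subdivision. The vertices, the center, and the midpoints of the sides are mapped to $\infty$, $0$, and $1$, respectively. The real polynomial $w\mapsto(1-\Ch_L(1-2w))/2$ has its critical values in $P$ and maps $P$ into $P$. The preimage of $\mathcal{C}$ under it cuts each half-plane into a fan of $L$ triangles with apex $\infty$ and bases in $[0,1]$.

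Hence $f$ has postcritical set $P$, it maps $P$ to the critical fixed point $\infty$, and $f(\mathcal{C})\subseteq\mathcal{C}$. So $f$ is hyperbolic, and its Fatou set is the basin of $\infty$.

As in \cite{BM,LS}, the \emph{$j$-tiles} are the closures of the components of $\ccx\setminus f^{-j}(\mathcal{C})$. They are triangles. Their sides are the \emph{$j$-edges} and their vertices are the \emph{$j$-vertices}. Since $\mathcal{C}$ is invariant, each $j$-tile is the union of $6L$ tiles of level $j+1$, its \emph{children}, according to the following rule.

\begin{quote}
The tile $T$ receives a central vertex $O$. For each side $AB$ of $T$ there is a path $O=Y_0,Y_1,\dots,Y_L$ ending on that side, and every $Y_i$ is joined to $A$ and to $B$.
\end{quote}

The two children $AY_{i-1}Y_i$ and $BY_{i-1}Y_i$ form a \emph{cell}, and their common edge is a \emph{rung}. The $L$ cells belonging to $AB$ form a \emph{leg} of $T$. The six children containing $O$ form the \emph{core} of $T$. For $j\geqslant1$ the $j$-tiles form a simplicial triangulation of the sphere. Its \emph{new} vertices, those that are not $(j-1)$-vertices, have degree $4$ or $6$, and every $j$-edge has a new endpoint.

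Two $j$-tiles are \emph{adjacent} if they are distinct and share an edge. Paths, connectedness, and distances of tiles refer to this relation. We denote by $\Nb_k(T)$ the set of $j$-tiles at distance at most $k$ from the $j$-tile $T$. For a set $S$ of $j$-tiles, $\partial S$ is the set of $j$-tiles outside $S$ that are adjacent to a member of $S$. A set of tiles is often identified with its union.

Let $\varphi_j\colon\ccx\to W$ be $f^j$ followed by $z\mapsto\operatorname{Re}z+\mathrm{i}\,|\operatorname{Im}z|$. It maps each $j$-tile $T$ homeomorphically onto $W$, and the $(j+n)$-tiles in $T$ onto the $n$-tiles in $W$. For a set $\Gamma$ of $n$-tiles in $W$, we denote its \emph{copy} in $T$ by $\Gamma_T$. Copies in adjacent tiles are mirror images across the common edge. The subdivisions of $W$ are invariant under the symmetry group $\mathfrak{S}_3$ of its barycentric subdivision.

\begin{definition}
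Let $T$ be a $j$-tile and $n\geqslant j$. A connected set of $n$-tiles in $T$ is called
\begin{itemize}
\item a \emph{crossing} of $T$ if it has edges on at least two sides of $T$;
\item a \emph{tripod} if it has edges on all three sides of $T$;
\item a \emph{barrier} if it contains all three vertices of $T$;
\item a \emph{spider} if it is both a tripod and a barrier.
\end{itemize}
\end{definition}

We will use the following facts.

\begin{enumerate}
\item[(T1)] \emph{A barrier and a crossing of $T$ of the same level share a tile.} Suppose that the crossing joins the sides $AB$ and $AD$. Draw curves through centers of tiles and midpoints of edges, one in the barrier from $A$ to $B$, and one in the crossing from $AB$ to $AD$. Their endpoints alternate on the boundary of $T$, so they meet.

\item[(T2)] \emph{Let $S$ be a set of $j$-tiles, $j\geqslant1$. A connected set of $n$-tiles with a member in $S$ and a member outside $S\cup\partial S$ contains a crossing of a tile of $\partial S$.} To see this, follow a path from its last visit to $S$.

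\item[(T3)] \emph{A crossing of $T$ of level greater than $j$ meets every cell of two legs of $T$.} In particular, a crossing of level $j+1$ has at least $2L$ members.

\item[(T4)] \emph{If $\Gamma$ is a tripod in $W$ and $S$ is a connected set of $j$-tiles, then $\bigcup_{T\in S}\Gamma_T$ is connected.} Indeed, the copies in adjacent tiles contain adjacent members.
\end{enumerate}

Put $\J_T:=\J\cap T$, and $r_j(x):=|(f^j)'(x)|^{-1}$ for $x\in\J$. Since $f$ is hyperbolic, there are $C\geqslant1$ and $0<\lambda_1<\lambda_2<1$ with
\begin{equation}\label{eq:rj}
C^{-1}\lambda_1^l\leqslant r_{j+l}(x)/r_j(x)\leqslant C\lambda_2^l\qquad(j,l\geqslant0).
\end{equation}

\begin{lemma}\label{lem:geometry}
Let $T$, $T'$ be $j$-tiles and $x\in\J_T$.
\begin{enumerate}
\item[(i)] $\J_T\cap\J_{T'}\neq\emptyset$ if and only if $T'\in\Nb_1(T)$.
\item[(ii)] $\diam\J_T\leqslant Cr_j(x)$, and $r_j(y)\asymp r_j(x)$ for $y\in\J_T$. If $y\in\J_{T'}$ and $T'\notin\Nb_1(T)$, then $|x-y|\geqslant c\,r_j(x)$.
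\item[(iii)] $\J_T$ is a continuum.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Vertices lie in the Fatou set, and distinct non-adjacent tiles meet only at vertices. Conversely, all high iterates of an edge contain a $0$-edge. So the iterates do not converge to $\infty$ uniformly on that edge, and the edge meets $\J$.

(ii) The branch of $f^{-j}$ onto $T$ extends univalently to a fixed simply connected domain in $\ccx\setminus P$ that contains the compact set $f^j(\J_T)$. The Koebe distortion theorem gives the first two assertions. For a fixed small $\varepsilon$, the disk $B(f^j(x),\varepsilon)$ is far from $P$, and it is either disjoint from $\mathcal{C}$ or cut by $\mathcal{C}$ into two pieces. Its pull-back at $x$ therefore meets only one $j$-tile or two adjacent ones. By the Koebe theorem, this pull-back contains $B(x,c\,r_j(x))$.

(iii) The $n$-tiles in $T$ form a connected set. By (i), (ii), and \eqref{eq:rj}, the compact set $\J_T$ is thus $\varepsilon$-chain connected for every $\varepsilon>0$.
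\end{proof}

\subsection{Widths}

A \emph{weight} is a non-negative function $\rho$ on the tiles of one level. We write $\rho(\Gamma):=\sum_{\tau\in\Gamma}\rho(\tau)$, and $\|\rho\|_{p,T}$ for the $\ell^p$ norm of $\rho$ on the tiles in $T$. The \emph{$p$-width} of a family $\mathcal{F}$ of sets of $n$-tiles in $W$ is
\[
\max_{\|\rho\|_{p,W}=1}\ \min_{\Gamma\in\mathcal{F}}\rho(\Gamma).
\]
It is continuous in $p\geqslant1$. Its power $-p$ is the combinatorial \emph{modulus} of $\mathcal{F}$, that is, the least value of $\|\rho\|_{p,W}^p$ over weights with $\rho(\Gamma)\geqslant1$ on $\mathcal{F}$. Modulus is monotone and subadditive in $\mathcal{F}$.

Let $a_n(p)\leqslant b_n(p)\leqslant\widehat b_n(p)$ be the $p$-widths of the crossings, the tripods, and the spiders of level $n$ in $W$. All three equal $1$ for $n=0$.

\section{The Assumptions}\label{sec:assumptions}

The following objects are fixed for the rest of the paper. Items (3) and (4) are used from Section~\ref{sec:harmonic} on.

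\begin{assumptions}\quad
\begin{enumerate}
\item $L$ is larger than an absolute constant, determined in the course of the proof.
\item $p=Q:=\inf\{p'\geqslant1: a_n(p')>1\text{ for some }n\}$, and $q:=p/(p-1)$.
\item $N\geqslant2$, and $\tau_+$, $\tau_-$ are two adjacent $N$-tiles, called the \emph{poles}, that lie in a common $1$-tile. Their common edge is $e_*$.
\item $u$ is the function on the $N$-tiles that minimizes $\sum|u(\tau)-u(\tau')|^p$, summed over adjacent pairs, subject to $u(\tau_+)=1$ and $u(\tau_-)=0$.
\end{enumerate}
\end{assumptions}

\section{The critical exponent}\label{sec:critical}

The main result of this section is the following theorem. The point is that its constants do not depend on $L$.

\begin{theorem}\label{thm:widths}
We have $1<p<2$, the bounds \eqref{eq:Qbounds} hold, and
\begin{equation}\label{eq:q}
3/2\leqslant(6L)^{1/q}\leqslant3 .
\end{equation}
Moreover, $1\lesssim a_n(p)\leqslant b_n(p)\leqslant\widehat b_n(p)\lesssim1$ for all $n\geqslant0$.
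\end{theorem}

By \eqref{eq:q}, $C^q\preceq1$ for every absolute constant $C$. We will use this without comment.

\begin{lemma}\label{lem:mult}
The following statements hold for every exponent $p'\geqslant1$.
\begin{enumerate}
\item[(i)] Let $S$ be a set of $j$-tiles and $\rho$ a weight on the $(j+n)$-tiles. There is a tripod $\Gamma$ in $W$ with $\sum_{T\in S}\rho(\Gamma_T)\leqslant b_n\sum_{T\in S}\|\rho\|_{p',T}$. The same holds for spiders, with $\widehat b_n$ in place of $b_n$.
\item[(ii)] $a_{l+n}\geqslant a_la_n$ and $b_{l+n}\leqslant b_lb_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Transport the restrictions of $\rho$ to $W$, add them, and use Minkowski's inequality.

(ii) Let $\rho_1$, $\rho_2$ be extremal weights of norm $1$ for $a_l$, $a_n$. For an $(l+n)$-tile $\tau$ in an $l$-tile $X$, put $\rho(\tau):=\rho_1(X)\rho_2(\varphi_l(\tau))$. This weight has norm $1$. Given a path of level $l+n$ between two sides of $W$, list the $l$-edges it passes through, including the first and the last, which lie on those sides. Between two distinct consecutive edges, the path crosses an $l$-tile, and these tiles form a crossing of $W$. So the path has weight at least $a_la_n$.

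Now let $\rho$ be any weight of level $l+n$ and norm $1$. Choose a tripod $S$ of level $l$ with $\sum_{X\in S}\|\rho\|_{p',X}\leqslant b_l$, and take $\Gamma$ from (i). By (T4), $\bigcup_{X\in S}\Gamma_X$ is a tripod. Its weight is at most $b_lb_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:widths}]
\emph{Step 1: the exponent.} The constant weight and (T3) give
\[
a_1(p')\geqslant2L\,(6L)^{-1/p'} .
\]
The right side exceeds $1$ at $p'=2$, so $p<2$.

The $1$-tiles of $W$ that avoid a given vertex of $W$ form a tripod. Each $1$-tile belongs to two of these three tripods. Averaging and H\"older's inequality give
\[
b_1(p')\leqslant\tfrac23(6L)^{1-1/p'} .
\]
If $a_l(p')>1$, then $b_n^l\geqslant b_{nl}\geqslant a_{nl}\geqslant a_l^n>1$ at the exponent $p'$, for every $n\geqslant1$. By continuity, $b_n(p)\geqslant1$ for all $n$. The bound on $b_1$ now gives $p>1$ and the first inequality in \eqref{eq:q}. By continuity from the left, $a_n(p)\leqslant1$ for all $n$. The bound on $a_1$ then gives the second inequality in \eqref{eq:q}, which is equivalent to $(2L)^{p-1}\leqslant3$. Both inequalities in \eqref{eq:Qbounds} follow.

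From now on the exponent is $p$. We have $b_1\leqslant2$, and since $L$ is large,
\begin{equation}\label{eq:theta}
(2L)^{p-1}\geqslant\tfrac32\cdot3^{1-p}\geqslant\tfrac43 .
\end{equation}

\emph{Step 2: crossings and tripods.} Let $A$, $B$, $D$ be the vertices of $W$. Let $M_n$ be the modulus of the crossings of level $n$ that join $AB$ to $AD$. By symmetry, $M_n\leqslant a_n^{-p}\leqslant3M_n$. For $n\geqslant1$, divide these crossings into two classes.

The first class consists of those that contain two adjacent tiles on opposite sides of a rung of level $1$. Such a crossing $\gamma$ also passes through one of the edges $OA$, $OB$, $OD$. When folded into one chamber by $\mathfrak{S}_3$, it is therefore a connected set with edges on all three walls of the chamber. Hence the union of its six images under $\mathfrak{S}_3$ is a tripod. By averaging, the modulus of the tripods is realized by an $\mathfrak{S}_3$-invariant weight $\rho$, and then $\rho(\gamma)\geqslant1/6$. So this class has modulus at most $36\,b_n^{-p}$.

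A crossing in the second class stays in the $2L$ tiles of level $1$ at $A$, and it crosses each of them between its two sides at $A$. Place on each of these tiles a weight realizing $M_{n-1}$ for that pair of sides, divided by $2L$. This shows that the class has modulus at most $(2L)^{1-p}M_{n-1}$. By \eqref{eq:theta},
\begin{equation}\label{eq:rec}
M_n\leqslant36\,b_n^{-p}+\tfrac34M_{n-1}.
\end{equation}

Since $b_n\geqslant1$ and $M_0=1$, we get $M_n\leqslant144$. Thus $a_n\gtrsim1$.

Fix $k$ with $144\,(3/4)^k\leqslant1/6$. For $n\geqslant k$, iterate \eqref{eq:rec} $k$ times and use $M_n\geqslant1/3$. We find $0\leqslant i<k$ with $b_{n-i}^{-p}\geqslant1/864$. Hence $b_n\leqslant b_1^i\,b_{n-i}\lesssim1$. For $n<k$ we have $b_n\leqslant2^k$.

\emph{Step 3: spiders.} Let $\rho$ be a weight of level $n\geqslant1$ and norm $1$. By Lemma~\ref{lem:mult}~(i), H\"older's inequality, and \eqref{eq:q}, there is a tripod $\Gamma$ whose copies in all the $1$-tiles of $W$ have total weight at most $3b_{n-1}$. At each vertex of $W$, choose a $1$-tile $X$ with $\|\rho\|_{p,X}\leqslant(2L)^{-1/p}$. In $X$, choose a spider of weight at most $(2L)^{-1/p}\,\widehat b_{n-1}$. It meets $\Gamma_X$ by (T1). The union of all these sets is a spider in $W$, so
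\[
\widehat b_n\leqslant3b_{n-1}+3(2L)^{-1/2}\,\widehat b_{n-1}.
\]
As $L$ is large, $\widehat b_n\lesssim1$.
\end{proof}

\section{Harmonic functions on tiles}\label{sec:harmonic}

In this section we prove Proposition~\ref{prop:neck}, the first of the two estimates described in the introduction.

Orient each $N$-edge $e$ transversally. For a function $\psi$ on the $N$-tiles, let $\delta\psi(e)$ be its difference across $e$, and let $\overline\psi(e)$ be the average of its two values. Define the \emph{current} by $\iota(e):=|\delta u(e)|^{p-2}\delta u(e)$ for $e\neq e_*$. By minimality, the total current out of each tile other than the poles is zero. Choose $\iota(e_*)$ so that this holds at the poles as well. Then
\begin{equation}\label{eq:harm}
\sum_e\iota(e)\,\delta\psi(e)=0\qquad\text{for every }\psi .
\end{equation}
Since the sphere is simply connected, there is a \emph{conjugate function} $v$ on the $N$-vertices whose difference along each $N$-edge is the current across it. Thus $|v(A)-v(B)|$ is the absolute value of the total current across a $j$-edge $AB$. For $N$-vertices $A$, $B$, put
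\[
\kappa(A,B):=|v(A)-v(B)|^{q-1}.
\]
Then $\kappa(A,B)=|\delta u(e)|$ for an $N$-edge $e=AB$ other than $e_*$. Also,
\begin{equation}\label{eq:quasi}
\kappa(A,D)\leqslant2^q\max\{\kappa(A,B),\kappa(B,D)\}.
\end{equation}

Let $|\nabla u|(\tau)$ be the $\ell^p$ norm of $\delta u$ on the three edges of $\tau$. For a set $S$ of tiles of a level $j\leqslant N$, put
\[
\E(S):=\sum_{\tau\subseteq S}|\nabla u|(\tau)^p,\qquad s(S):=\E(S)^{1/p},
\]
and let $\osc_Su$ be the oscillation of $u$ on the $N$-tiles in $S$. For a $j$-tile $T$, let $\Delta(T)$ be its distance to the $j$-tiles containing the poles. A child $X$ of $T$ has $\Delta(X)\geqslant\Delta(T)$. By (T2) and (T3),
\begin{equation}\label{eq:far}
\Delta(X)\geqslant2L\qquad\text{if }\Delta(T)\geqslant2 .
\end{equation}
Crossings, barriers, and spiders in Sections~\ref{sec:harmonic} and~\ref{sec:nondeg} have level $N$.

\subsection{Local estimates}

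By truncation, $0\leqslant u\leqslant1$. For $t\in[0,1]$,
\begin{equation}\label{eq:max}
\text{the sets $\{u\geqslant t\}$ and $\{u\leqslant t\}$ are connected and contain $\tau_+$ and $\tau_-$, respectively.}
\end{equation}
Indeed, for $t>0$, a component of $\{u\geqslant t\}$ without $\tau_+$ would contain no pole and would have positive outgoing current. The other case is symmetric.

By Theorem~\ref{thm:widths}, each tile carries a weight of level $N$ and norm $\lesssim1$ that gives every crossing weight at least $1$. Let $S$ be a set of $j$-tiles, $j\geqslant1$. Let $\rho$ be such a weight on each tile of $\partial S$, and zero elsewhere. Put
\[
\psi_S(\tau):=\max\bigl\{0,\ 1-\min\nolimits_\gamma\rho(\gamma)\bigr\},
\]
where $\gamma$ runs over the paths from an $N$-tile in $S$ to $\tau$. Then $\psi_S=1$ in $S$, and $\psi_S=0$ outside $S\cup\partial S$ by (T2). Across an edge, $|\delta\psi_S|$ is at most the larger of the two values of $\rho$. So $\delta\psi_S$ is supported on the edges of $N$-tiles in $\partial S$, and
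\begin{equation}\label{eq:cutoff}
\|\delta\psi_S\|_p^p\lesssim\operatorname{card}(\partial S).
\end{equation}

\begin{lemma}\label{lem:local}
Let $T$ be a $j$-tile with $\Delta(T)\geqslant4$.
\begin{enumerate}
\item[(i)] $\kappa(A,B)\preceq s(T)$ for all vertices $A$, $B$ of $T$. More precisely, $|v(A)-v(B)|\lesssim\E(T)^{1/q}$.
\item[(ii)] $T$ contains a barrier $\Gamma$ with $\osc_\Gamma u\lesssim s(T)$.
\item[(iii)] Choose any barrier in each of the three tiles adjacent to $T$. Then all values of $u$ in $T$ lie between its least and greatest values on these barriers.
\item[(iv)] $\osc_Tu\lesssim s(\Nb_1(T))$.
\item[(v)] $s(T)\lesssim\osc_{\Nb_3(T)}u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Define $\psi$ in $T$ as $\psi_S$ was defined, using paths in $T$ that start on the side $AB$. It vanishes on the tiles along the other two sides. Extend it by $1$ across $AB$ and by $0$ across those sides. The sum $\sum\iota\,\delta\psi$ over the edges of the $N$-tiles in $T$ does not depend on the values of $\psi$ in $T$, because the current has no divergence. So it equals $\pm(v(A)-v(B))$. On these edges $\delta\psi$ has norm $\lesssim1$, and H\"older's inequality applies.

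(ii) On a connected set $\Gamma$ we have $\osc_\Gamma u\leqslant\sum_{\tau\in\Gamma}|\nabla u|(\tau)$. Apply the bound $\widehat b_{N-j}\lesssim1$ to the weight $|\nabla u|$.

(iii) By \eqref{eq:max}, an $N$-tile $\tau\subseteq T$ is joined to $\tau_+$ by a path on which $u\geqslant u(\tau)$. By (T2) and (T1), this path meets one of the barriers. The lower bound is proved in the same way.

(iv) Apply Lemma~\ref{lem:mult}~(i) to spiders, with $S=\Nb_1(T)$ and $\rho=|\nabla u|$. Then use (T4) and (iii).

(v) Let $m$ and $M$ be the least and greatest values of $u$ in $\Nb_3(T)$. Put $\zeta:=M-(M-m)\psi_{\Nb_1(T)}$. Let $\xi:=\max\{u-\zeta,0\}$ in $\Nb_3(T)$ and $\xi:=0$ elsewhere. Then $\xi$ is supported in $\Nb_2(T)$, and $\xi=u-m$ in $\Nb_1(T)$. Therefore $\delta\xi=\omega\cdot(\delta u-\delta\zeta)$ for a function $\omega$ on edges with values in $[0,1]$. We may take $\omega=1$ on the edges of the $N$-tiles in $T$, and $\omega(e_*)=0$. By \eqref{eq:harm} and H\"older's inequality,
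\[
\sum\omega|\delta u|^p=\sum\omega\,\iota\,\delta\zeta\leqslant\Bigl(\sum\omega|\delta u|^p\Bigr)^{1/q}\|\delta\zeta\|_p .
\]
Since $\|\delta\zeta\|_p\lesssim M-m$ by \eqref{eq:cutoff}, the claim follows.
\end{proof}

\subsection{Long legs}

\begin{proposition}\label{prop:neck}
Let $T$ be a $j$-tile with $j<N$ and $\Delta(T)\geqslant4$. Every crossing $\gamma$ of $T$ satisfies
\[
s(T)\preceq\osc_\gamma u+e^{-cL}s(\Nb_1(T)).
\]
\end{proposition}

\begin{proof}
The two legs attached to a side $AB$ of $T$, one in $T$ and one in the adjacent tile, form a chain of $2L$ cells. The current along the chain is $\pm(v(A)-v(B))$ at every cell. By Lemma~\ref{lem:local}~(i), applied to the two tiles of a cell $\Lambda$ of the chain,
\begin{equation}\label{eq:cellcurrent}
|v(A)-v(B)|\lesssim\E(\Lambda)^{1/q}.
\end{equation}
Here and below, \eqref{eq:far} allows us to apply Lemma~\ref{lem:local} at level $j+1$.

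\emph{Step 1: an energy inequality.} Let $S$ be a set of $(j+1)$-tiles in $\Nb_1(T)$ such that $\partial S$ consists of two or three mutually non-adjacent cells $\Lambda_k$. Assume that each $\Lambda_k$ is an inner cell of one of the chains, with $S$ on exactly one side of it. Let $\widehat\Lambda_k$ be $\Lambda_k$ together with its two neighboring cells. Let $I_k$ be the current from $S$ into $\Lambda_k$, so that $\sum_kI_k=0$. Let $u_k$ be any value of $u$ in $\Lambda_k$. We claim that
\begin{equation}\label{eq:energy}
\E(S)\lesssim\sum_k\E(\widehat\Lambda_k)+\Bigl|\sum_ku_kI_k\Bigr|.
\end{equation}

Write $\psi:=\psi_S$. Since $\delta(\psi u)=\overline\psi\,\delta u+\overline u\,\delta\psi$, equation \eqref{eq:harm} gives
\[
\tfrac12\E(S)\leqslant\sum\overline\psi\,|\delta u|^p=-\sum\overline u\,\iota\,\delta\psi .
\]
Consider the edges of the $N$-tiles in $\Lambda_k$. On them, $\sum\iota\,\delta\psi=I_k$, as in the proof of Lemma~\ref{lem:local}~(i). Also $\sum|\iota\,\delta\psi|\lesssim\E(\Lambda_k)^{1/q}$ by \eqref{eq:cutoff}, and $|\overline u-u_k|\lesssim\E(\widehat\Lambda_k)^{1/p}$ by Lemma~\ref{lem:local}~(iv). This proves \eqref{eq:energy}.

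\emph{Step 2: a leg traversed by $\gamma$.} Put $\eta:=\osc_\gamma u$. Consider a leg of $T$ all of whose cells meet $\gamma$, and let $I$ be the absolute value of its current. Fix a middle cell, and let $F(t)$ be the energy of the cells at most $t$ steps from it. For an integer $t$ with $1\leqslant t\leqslant L/3$, apply \eqref{eq:energy} to these cells, choosing the values $u_k$ on $\gamma$. By \eqref{eq:cellcurrent} and Young's inequality, the last term is at most $\eta I\lesssim\eta^p+\E(\Lambda_1)$. Hence
\[
F(t-1)\leqslant C\bigl(F(t+2)-F(t-1)\bigr)+C\eta^p .
\]
It follows that $F(t-1)\leqslant\frac{C}{C+1}F(t+2)+\eta^p$. Iteration gives $F(0)\lesssim\eta^p+e^{-cL}\E(T)$. By \eqref{eq:cellcurrent},
\begin{equation}\label{eq:smallcurrent}
I^q\preceq\eta^p+e^{-cL}\E(T).
\end{equation}
By (T3), this holds for two legs of $T$. The three currents out of $T$ add up to zero. So \eqref{eq:smallcurrent} holds with $I$ the largest of their absolute values, which is our meaning of $I$ from now on.

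\emph{Step 3: the junction.} Let $S_t$ consist of $T$ and the first $t$ cells beyond $T$ in each of the three chains, and put $G(t):=\E(S_t)$. For an integer $t$ with $1\leqslant t\leqslant L/2$, apply \eqref{eq:energy} to $S_t$. The set $S_{t+2}$ has at most $12L$ tiles of level $j+1$. By Lemma~\ref{lem:local}~(iv), H\"older's inequality, and \eqref{eq:q},
\[
|u_k-u_{k'}|\lesssim\sum_{X\in S_{t+2}}s(X)\leqslant(12L)^{1/q}\,G(t+2)^{1/p}\lesssim G(t+2)^{1/p}.
\]
Since $\sum_kI_k=0$, the last term in \eqref{eq:energy} is $\lesssim I\,G(t+2)^{1/p}$. By Young's inequality,
\[
G(t-1)\leqslant C\bigl(G(t+2)-G(t-1)\bigr)+\tfrac12G(t+2)+(CI)^q .
\]
Thus $G(t-1)\leqslant\frac{C+1/2}{C+1}\,G(t+2)+(CI)^q$. Iteration gives
\[
\E(T)=G(0)\preceq I^q+e^{-cL}\E(\Nb_1(T)).
\]
Combine this with \eqref{eq:smallcurrent} and take $p$-th roots.
\end{proof}

\section{Non-degeneracy}\label{sec:nondeg}

This section is devoted to the following theorem.

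\begin{theorem}\label{thm:nondeg}
Let $T$ be a $j$-tile with $j\leqslant N$ and $\Delta(T)\geqslant20$. Then $s(T)>0$ and
\[
s(\Nb_1(T))+\osc_Tu\preceq s(T).
\]
If $j<N$, then every crossing $\gamma$ of $T$ satisfies $s(T)\preceq\osc_\gamma u$.
\end{theorem}

\subsection{Slits}

For an $N$-vertex $A$, let $U_A$ be the smallest closed interval containing the values of $u$ on the $N$-tiles at $A$. One may picture $A$ as the horizontal slit $U_A\times\{v(A)\}$. For a tile $T$ of any level $j\leqslant N$, put
\[
\sigma(T):=\min\{|U_A|:A\text{ is a vertex of }T\}.
\]

\begin{lemma}\label{lem:slits}
Distinct $N$-vertices $A$, $B$ satisfy $|U_A\cap U_B|\preceq\kappa(A,B)$.
\end{lemma}

\begin{proof}
Let $\lambda:=|U_A\cap U_B|$, and suppose $\lambda>0$. Let $t\in U_A\cap U_B$ not be a value of $u$. By \eqref{eq:max}, the edges between $\{u>t\}$ and $\{u<t\}$ form a minimal cut in the adjacency graph. By planar duality, they form a simple cycle of the triangulation. This cycle contains $e_*$, $A$, and $B$. On each of its edges other than $e_*$, the current flows from $\{u>t\}$ to $\{u<t\}$. So $v$ is monotone on the arc $\ell_t$ of the cycle that joins $A$ to $B$ and avoids $e_*$. Hence
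\[
\sum_{e\in\ell_t}|\iota(e)|=|v(A)-v(B)| .
\]
Let $w(e)$ be the Lebesgue measure of the set of $t$ with $e\in\ell_t$. Then $w(e)\leqslant|\delta u(e)|$ and $w(e_*)=0$, so
\begin{equation}\label{eq:w}
\sum_ew(e)^p\leqslant\sum_ew(e)\,|\iota(e)|=\lambda\,|v(A)-v(B)| .
\end{equation}

Let $j$ be the first level at which both $A$ and $B$ are vertices. One of them, say $A$, belongs to at most six $j$-tiles. Give each $N$-tile the sum of $w$ over its edges as weight. By Lemma~\ref{lem:mult}~(i) and Theorem~\ref{thm:widths}, there is a tripod whose copies in the $j$-tiles at $A$ have total weight $\lesssim\|w\|_p$. These copies contain a closed walk that passes once through each $j$-edge at $A$ and through no other $j$-edge.

This walk crosses a simple path of $j$-edges from $A$ to $B$ exactly once. The parity of the crossing number is the same for all edge paths from $A$ to $B$, so the walk passes through an edge of every $\ell_t$. Integrating over $t$, we obtain $\lambda\lesssim\|w\|_p$. With \eqref{eq:w}, this gives $\lambda^{p-1}\lesssim|v(A)-v(B)|$. Raise this inequality to the power $q-1=1/(p-1)$.
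\end{proof}

\begin{corollary}\label{cor:three}
Let $A_1$, $A_2$, $A_3$ be distinct $N$-vertices, $x\in\R$, and $t\geqslant0$. Suppose that each $U_{A_i}$ meets $[x-t,x+t]$, and that $\kappa(A_i,A_k)\leqslant t$ for all $i$, $k$. Then $\min_i|U_{A_i}|\preceq t$.
\end{corollary}

\begin{proof}
Let $m$ be the minimum, and suppose $m>2t$. Each interval contains $[x+t,x+m/2]$ or $[x-m/2,x-t]$. Two of them contain the same one, so $m/2-t\preceq t$ by Lemma~\ref{lem:slits}.
\end{proof}

A barrier in $T$ contains an $N$-tile at each vertex of $T$. So Corollary~\ref{cor:three} and Lemma~\ref{lem:local}~(i),~(ii) give
\begin{equation}\label{eq:sigmas}
\sigma(T)\preceq s(T)\qquad\text{if }\Delta(T)\geqslant4 .
\end{equation}
Our aim is the reverse inequality.

\subsection{Propagation of smallness}

\begin{definition}
Let $H\geqslant1$. A tile $T$ is \emph{$H$-controlled} if $\kappa(A,B)\leqslant H\sigma(T)$ for all its vertices $A$, $B$, and it contains a barrier $\Gamma(T)$ with $\osc_{\Gamma(T)}u\leqslant H\sigma(T)$.
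\end{definition}

\begin{lemma}\label{lem:propagate}
Let $T$ be a $j$-tile, $1\leqslant j\leqslant N$.
\begin{enumerate}
\item[(i)] If all tiles of $\Nb_3(T)$ are $H$-controlled and $T'$ is adjacent to $T$, then
\[
\sigma(T')+\osc_{\Gamma(T)\cup\Gamma(T')}u\leqslant(HL)^C\sigma(T).
\]
\item[(ii)] If all tiles of $\Nb_8(T)$ are $H$-controlled and $\Delta(T)\geqslant10$, then
\[
\max_{T'\in\Nb_5(T)}\sigma(T')+\osc_{\Nb_4(T)}u+s(\Nb_1(T))\leqslant(HL)^C\sigma(T).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $AB$ be the common edge, with $A$ a new vertex. Let $B,D_0,\dots,D_r$ be the neighbors of $A$ in cyclic order, where $T=ABD_0$, $T'=ABD_r$, and $r\leqslant4$. All the tiles at $A$ belong to $\Nb_3(T)$. Let $x$ be a value of $u$ on $\Gamma(T)$. Put
\[
t_i:=(HL)^{K(i+1)}\sigma(T),
\]
where $K\geqslant2$ is an absolute constant chosen below.

Suppose first that $|U_A|\leqslant t_r$ or $|U_B|\leqslant t_r$. Then $\sigma(T')\leqslant t_r$. On each of the two barriers, $u$ takes a value in that short interval, and (i) follows.

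Suppose now that $|U_A|>t_r$ and $|U_B|>t_r$. We show by induction on $i\leqslant r$ that
\begin{equation}\label{eq:induct}
U_{D_i}\subseteq[x-t_i,x+t_i].
\end{equation}
For $i=0$, we have $\sigma(T)=|U_{D_0}|$, and $U_{D_0}$ contains a value of $u$ on $\Gamma(T)$. This gives \eqref{eq:induct}.

Assume \eqref{eq:induct} for some $i<r$. The controlled tile $AD_iD_{i+1}$ then has $\sigma\leqslant2t_i$. So $U_{D_{i+1}}$ comes within $3Ht_i$ of $x$, and $\kappa(A,D_{i+1})\leqslant2Ht_i$. The intervals $U_A$ and $U_B$ come within $H\sigma(T)$ of $x$, and $\kappa(A,B)\leqslant H\sigma(T)$. By \eqref{eq:quasi} and Corollary~\ref{cor:three},
\[
\min\bigl\{|U_A|,|U_B|,|U_{D_{i+1}}|\bigr\}\leqslant L^CHt_i ,
\]
where $C$ does not depend on $K$. Choose $K$ so large that $L^CHt_i+3Ht_i\leqslant t_{i+1}$. Then the minimum is $|U_{D_{i+1}}|$, and \eqref{eq:induct} holds for $i+1$.

In particular $\sigma(T')\leqslant2t_r$, and $u$ takes a value within $t_r$ of $x$ on $\Gamma(T')$. This proves (i).

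(ii) Apply (i) along paths of length at most $5$ from $T$. This bounds $\sigma$ on $\Nb_5(T)$, and also the oscillation of $u$ on the union of the barriers of $\Nb_5(T)$. Lemma~\ref{lem:local}~(iii) then bounds $\osc_{\Nb_4(T)}u$, and Lemma~\ref{lem:local}~(v) bounds $s(\Nb_1(T))$.
\end{proof}

\begin{lemma}\label{lem:base}
Every $N$-tile is $2^q$-controlled. Moreover, $|U_A|>0$ for every $N$-vertex $A$.
\end{lemma}

\begin{proof}
An $N$-tile is a barrier in itself, with zero oscillation. Let $A$, $B$, $D$ be its vertices. If neither $AB$ nor $AD$ is $e_*$, then $\kappa(A,B)$ and $\kappa(A,D)$ are at most $|U_A|$, and \eqref{eq:quasi} applies. Otherwise $|U_A|=1$. In that case we use that every current has absolute value at most $2$, since $|\iota|\leqslant1$ off $e_*$. In both cases all three values of $\kappa$ are at most $2^q|U_A|$.

The endpoints of $e_*$ have $U=[0,1]$. Suppose that the interval of the third vertex of $\tau_+$ were a point. Then the other two edges of $\tau_+$ would carry no current, and so $\iota(e_*)=0$. Equation \eqref{eq:harm} with $\psi=u$ would give $\delta u=0$ off $e_*$. This is impossible, because the poles are joined by a path that avoids $e_*$. Hence $\sigma(\tau_+)>0$. By Lemma~\ref{lem:propagate}~(i), $\sigma$ is positive on all $N$-tiles.
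\end{proof}

\subsection{Induction on levels}

\begin{proposition}\label{prop:controlled}
There is an absolute constant $C_0$ such that every $j$-tile $T$ with $j\leqslant N$ and $\Delta(T)\geqslant10$ is $L^{C_0}$-controlled.
\end{proposition}

\begin{proof}
We use downward induction on $j$. The case $j=N$ follows from Lemma~\ref{lem:base} if $C_0$ is large enough. Let $1\leqslant j<N$, and assume the assertion at level $j+1$. In this proof, the constants $C$, $C'$, $C_1$, $C_2$, and $c$ do not depend on $C_0$.

\emph{Step 1: a crude bound.} Let $T$ be a $j$-tile with $\Delta(T)\geqslant2$. Choose a vertex $A$ with $|U_A|=\sigma(T)$, and a tile $X$ of the core of $T$ that contains $A$. Then $\sigma(X)\leqslant\sigma(T)$, and the core lies in $\Nb_3(X)$. By \eqref{eq:far} and the inductive hypothesis, Lemma~\ref{lem:propagate}~(ii) applies to $X$ with $H=L^{C_0}$. So the oscillation of $u$ on the core, and $\sigma$ on each of its six tiles, are at most $L^{C(C_0+1)}\sigma(T)$.

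The $N$-tiles in the core form a barrier in $T$. Each vertex $B$ of $T$ shares a controlled tile of the core with the central vertex $O$, which bounds $\kappa(O,B)$. By \eqref{eq:quasi}, the tile $T$ is $L^{C'(C_0+1)}$-controlled.

\emph{Step 2: improving the bound.} Now let $\Delta(T)\geqslant10$. Step 1 applies to every tile of $\Nb_8(T)$. By Lemma~\ref{lem:propagate}~(ii),
\[
s(\Nb_1(T))\leqslant L^{C_2(C_0+1)}\sigma(T).
\]
Let $A$ again be a vertex with $|U_A|=\sigma(T)$. The $N$-tiles in $T$ that contain $A$ form a crossing, on which $u$ oscillates by at most $\sigma(T)$. By Proposition~\ref{prop:neck},
\[
s(T)\leqslant L^{C_1}\bigl(1+e^{-cL}L^{C_2(C_0+1)}\bigr)\sigma(T).
\]
Suppose that
\begin{equation}\label{eq:largeL}
e^{-cL}L^{C_2(C_0+1)}\leqslant1 .
\end{equation}
Then $s(T)\leqslant2L^{C_1}\sigma(T)$. By Lemma~\ref{lem:local}~(i) and~(ii), the tile $T$ is $L^{C_1+C}$-controlled.

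We first fix $C_0\geqslant C_1+C$, large enough for the case $j=N$. We then take $L$ so large that \eqref{eq:largeL} holds. This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
By Proposition~\ref{prop:controlled}, Lemma~\ref{lem:propagate}~(ii), and \eqref{eq:sigmas},
\[
s(\Nb_1(T))+\osc_Tu\preceq\sigma(T)\preceq s(T).
\]
We have $\sigma(T)>0$ by Lemma~\ref{lem:base}, so $s(T)>0$. For a crossing $\gamma$, Proposition~\ref{prop:neck} now gives
\[
s(T)\leqslant L^C\osc_\gamma u+L^Ce^{-cL}s(T).
\]
Since $L$ is large, the last term is at most $s(T)/2$.
\end{proof}

\section{The Loewner metric}\label{sec:metric}

We now fix $L$ and let $N\to+\infty$. Constants may depend on $L$, but not on $N$ or on the level.

\subsection{The limit function}

Fix two $1$-tiles $T_0$ and $T_*$ at distance at least $20$. For each $N$, place the poles in $T_0$, and write $u_N$, $s_N$ for the corresponding $u$, $s$. All tiles in $T_*$ then satisfy $\Delta\geqslant20$. Consider the folding map
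\[
\Phi:=(\varphi_1|_{T_*})^{-1}\circ\varphi_0\colon\ccx\to T_* .
\]
It maps each $j$-tile homeomorphically onto a $(j+1)$-tile and respects subdivision. It sends adjacent tiles to tiles that are adjacent or equal.

\begin{proposition}\label{prop:limit}
There are a continuous function $h\colon\J\to\R$, numbers $m(T)>0$ indexed by all tiles, and constants $0<\vartheta_1<\vartheta_2<1$ with the following properties.
\begin{enumerate}
\item[(i)] $m(T)^Q=\sum_Xm(X)^Q$, where $X$ runs over the children of $T$. Each child satisfies $\vartheta_1m(T)\leqslant m(X)\leqslant\vartheta_2m(T)$.
\item[(ii)] $m(T)\asymp m(T')$ for adjacent tiles $T$, $T'$.
\item[(iii)] $\osc_{\J_T}h\leqslant Cm(T)$.
\item[(iv)] Let $T$ have level at least $1$. If a continuum $K\subseteq\J$ meets $T$ and is not contained in $\Nb_1(T)$, then $\osc_Kh\geqslant c\,m(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a tile $T$ of level less than $N$, put $m_N(T):=s_N(\Phi(T))/s_N(T_*)$. For $x\in\J$, choose an $(N-1)$-tile $\tau$ containing $x$, and put
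\[
h_N(x):=\frac{u_N(\Phi(\tau))-\min_{T_*}u_N}{s_N(T_*)} .
\]
Theorem~\ref{thm:nondeg} gives (ii) and (iii) for $m_N$ and $h_N$ at levels less than $N-1$. The identity in (i) holds because energy is additive. The $6L$ children of a tile form a connected set, so their values of $m_N$ are comparable. This gives the inequalities in (i).

The functions $h_N$ are uniformly bounded. By (i)--(iii) and Lemma~\ref{lem:geometry}~(ii), they are asymptotically equicontinuous. Along a subsequence, $h_N$ converges uniformly to a continuous function $h$, and $m_N(T)$ converges to some $m(T)$ for every $T$. Properties (i)--(iii) pass to the limit.

Let $K$ be as in (iv). By Lemma~\ref{lem:geometry}~(i), the $(N-1)$-tiles that meet $K$ form a connected set. By (T2), it contains a crossing of a tile $T'$ adjacent to $T$. The image of this crossing under $\Phi$ is a crossing of $\Phi(T')$ of level $N$. By Theorem~\ref{thm:nondeg} and (i)--(iii),
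\[
\osc_Kh_N\geqslant c\,m_N(T)-C\vartheta_2^N .
\]
Let $N\to+\infty$ along the subsequence.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on $Q$ were proved in Theorem~\ref{thm:widths}. Define
\[
d(x,y):=\inf\{\osc_Kh: K\subseteq\J\text{ is a continuum containing $x$ and $y$}\}.
\]
The triangle inequality follows by taking unions of continua. For each $x\in\J$, choose a decreasing sequence of $j$-tiles $T_j(x)$ containing $x$, and put $m_j(x):=m(T_j(x))$.

\emph{(i) Quasisymmetry.} For $x\neq y$, let $n=n(x,y)$ be the largest level at which $y$ belongs to a tile of $\Nb_1(T_n(x))$. We claim that
\begin{equation}\label{eq:visual}
d(x,y)\asymp m_n(x)\qquad\text{and}\qquad|x-y|\asymp r_n(x).
\end{equation}
By Lemma~\ref{lem:geometry}, the points $x$ and $y$ lie in a continuum $\J_{T_n(x)}\cup\J_{T'}$ with $T'\in\Nb_1(T_n(x))$. The upper bounds follow from Proposition~\ref{prop:limit}~(ii),~(iii) and Lemma~\ref{lem:geometry}~(ii). The lower bounds follow from Proposition~\ref{prop:limit}~(i),~(iv), Lemma~\ref{lem:geometry}~(ii), and \eqref{eq:rj}, because $y$ lies outside $\Nb_1(T_{n+1}(x))$.

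So $d$ is a metric. By \eqref{eq:visual}, \eqref{eq:rj}, and Proposition~\ref{prop:limit}~(i), each of the ratios $d(x,y)/d(x,z)$ and $|x-y|/|x-z|$ lies between two decreasing exponential functions of $n(x,y)-n(x,z)$ on each of the ranges where this difference is positive or negative. Hence $d(x,y)/d(x,z)\leqslant C\max\{t^\alpha,t^{1/\alpha}\}$, where $t:=|x-y|/|x-z|$ and $\alpha>0$ is a constant. This proves (i).

\emph{(ii) Regularity.} Choose a point $x_T\in\J_T$ for each tile $T$. Let $\mu$ be a weak$^*$ limit point of the measures $\sum_Tm(T)^Q\delta_{x_T}$, summed over the $n$-tiles, as $n\to+\infty$. The set $\J_T$ is closed, and it has a neighborhood in $\J$ that misses the tiles of the same level outside $\Nb_1(T)$. Therefore
\[
m(T)^Q\leqslant\mu(\J_T)\leqslant\sum_{T'\in\Nb_1(T)}m(T')^Q\leqslant Cm(T)^Q .
\]
Given $x$ and a small $r>0$, choose $j$ with $m_j(x)\asymp r$. By \eqref{eq:visual}, there is a constant $l$ such that the $d$-ball $B(x,r)$ contains $\J_{T_{j+l}(x)}$ and is contained in $\Nb_1(T_{j-l}(x))$. Hence $\mu(B(x,r))\asymp r^Q$.

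\emph{(iii) The Loewner property.} Distances and diameters now refer to $d$. Let $E$, $F$ be disjoint non-degenerate continua. Suppose that $x\in E$ and $y\in F$ satisfy
\[
d(x,y)\leqslant t\min\{\diam E,\diam F\}.
\]
Let $j\geqslant1$ be the least level such that $E\not\subseteq\Nb_1(T_j(x))$ and $F\not\subseteq\Nb_1(T_j(y))$. If $j>1$, we may assume that $E\subseteq\Nb_1(T_{j-1}(x))$. Then $d(x,y)\leqslant Ct\,m_{j-1}(x)$, so $n(x,y)\geqslant j-C(t)$ by \eqref{eq:visual}. In all cases, $\Nb_1(T_j(x))\cup\Nb_1(T_j(y))$ lies in a connected set $S$ of at most $C(t)$ tiles of level $j$.

Let $\varrho$ be admissible for the curves joining $E$ to $F$, with $\int\varrho^Q\,\mathrm{d}\mu<+\infty$. By the Vitali--Carath\'eodory theorem, it suffices to consider $\varrho$ that is lower semicontinuous and has a positive lower bound. For $n>j$, define a weight on the $n$-tiles by
\[
\rho(\tau):=\diam(\J_\tau)\,\inf_{\J_\tau}\varrho .
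\]
We have $\diam(\J_\tau)^Q\leqslant C\mu(\J_\tau)$, and each point of $\J$ lies in at most two $n$-tiles. So $\|\rho\|_Q\leqslant C\|\varrho\|_{L^Q(\mu)}$.

By Lemma~\ref{lem:mult}~(i), Theorem~\ref{thm:widths}, and (T4), there is a spider whose copies in the tiles of $S$ form a connected set of weight at most $C(t)\|\varrho\|_{L^Q(\mu)}$. The $n$-tiles that meet $E$ contain a crossing of a tile of $S$ by (T2), and the same is true for $F$. By (T1), there is thus a simple path $\tau_1,\dots,\tau_k$ of $n$-tiles, of weight at most $C(t)\|\varrho\|_{L^Q(\mu)}$, such that $\tau_1$ meets $E$ and $\tau_k$ meets $F$. Choose $z_0\in E\cap\tau_1$, $z_k\in F\cap\tau_k$, and $z_i\in\J_{\tau_i}\cap\J_{\tau_{i+1}}$ for $0<i<k$. Then
\[
\sum_{i=1}^kd(z_{i-1},z_i)\inf_{\J_{\tau_i}}\varrho\leqslant C(t)\|\varrho\|_{L^Q(\mu)} .
\]
These discrete paths have bounded length, and their steps tend to zero as $n\to+\infty$. By the Arzel\`a--Ascoli argument, a subsequence converges to a rectifiable curve from $E$ to $F$. The displayed bound passes to the integral along this curve of every continuous function between $0$ and $\varrho$. By monotone convergence, it passes to the integral of $\varrho$. Therefore $1\leqslant C(t)\|\varrho\|_{L^Q(\mu)}$, which proves (iii).

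\emph{The topology of $\J$.} By Lemma~\ref{lem:geometry}, $\J$ is a locally connected continuum. It is nowhere dense in $\ccx$, because the Fatou set is not empty. By Whyburn's theorem \cite{Wh}, it is a Sierpi\'nski carpet provided it has no local cut point.

Suppose that $x$ separates a connected open neighborhood $V$. For all small $r$, two fixed components of $V\setminus\{x\}$ contain continua of diameter comparable to $r$ inside $B(x,r)$. A curve joining these continua passes through $x$ or leaves $V$. In an Ahlfors $Q$-regular space with $Q>1$, the modulus of the curves joining $B(x,r)$ to the complement of $B(x,R)$ is at most $C(\log(R/r))^{1-Q}$ for $2r<R$ \cite{HK}. In particular, the non-constant curves through $x$ have modulus zero. So the modulus between our two continua tends to zero with $r$, which contradicts (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
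By Theorems~\ref{thm:main} and~\ref{thm:tyson}, both conformal dimensions of the Julia set of $f_L$ equal $Q$, and $d$ attains them. By \eqref{eq:Qbounds}, $Q>1$ for each large $L$, and $Q\to1$ as $L\to+\infty$. So this quasisymmetry invariant takes infinitely many values.
\end{proof}

\end{document}
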